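# Moreira's theorem for complex Lagrange spectra and for all cusped hyperbolic orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L\subset M$ be the Lagrange and Markov spectra of a noncompact finite-volume real hyperbolic orbifold of any dimension. Let $D(t)$ be the Hausdorff dimension of the set of boundary points with Lagrange constant at most $t$. We prove that $D$ is continuous and that $L\cap(-\infty,t)$ and $M\cap(-\infty,t)$ have dimension $\min\{1,2D(t)\}$. Both sets have positive Lebesgue measure when $D(t)>1/2$. This applies in particular to the full complex spectra of every imaginary quadratic field.

## 1. Introduction

### The spectra

Let $\mathbb H=\{(x,y):x\in\mathbb R^n,\ y>0\}$ be hyperbolic space, $n\ge1$. Let $\Gamma$ be a nonuniform lattice of isometries, with set of parabolic points $\Pi$. Choose functions
$$H_p(x,y)=\frac{2h_p\,y}{|x-p|^2+y^2},\qquad p\in\Pi,\quad h_p>0,$$
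(with $H_\infty=2h_\infty y$ if $\infty\in\Pi$) such that $H_{gp}\circ g=H_p$ for $g\in\Gamma$. This amounts to choosing one positive constant for each cusp. The *height* is $H=\max_pH_p$, and the height of a tangent vector is that of its base point.

Let $\phi_s$ be the geodesic flow, and let $v^\pm$ be the endpoints of the geodesic through a unit vector $v$. Put
$$k(v^+)=\limsup_{s\to+\infty}H(\phi_sv),\qquad m(v)=\sup_{s\in\mathbb R}H(\phi_sv).$$
The *Lagrange spectrum* $L$ and the *Markov spectrum* $M$ are the sets of finite values of $k$ and $m$. Define
$$D(t)=\dim_H\{\xi\in\partial\mathbb H:k(\xi)\le t\}.$$

For example, let $\mathcal O$ be $\mathbb Z$ or the ring of integers of an imaginary quadratic field. Take $\Gamma=\mathrm{PSL}_2(\mathcal O)$ and
$$H(x,y)=\max_{(a,b)\in\mathcal O^2\setminus0}\frac{2y}{|bx-a|^2+|b|^2y^2}.$$
Then $k(\xi)=\limsup_{|b|\to\infty}(|b|\,|b\xi-a|)^{-1}$ is the usual Lagrange constant. The set $M$ is the usual Markov spectrum of binary quadratic forms, real indefinite or complex respectively.

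### Results

**Theorem 1.** For every $n\ge1$, every nonuniform lattice $\Gamma$ and every height $H$, the following hold.

**(a)** The function $D$ is continuous on $\mathbb R$.

**(b)** For every $t$,
$$\dim_H\big(L\cap(-\infty,t)\big)=\dim_H\big(M\cap(-\infty,t)\big)=\overline{\dim}_B\big(M\cap(-\infty,t]\big)=\min\{1,2D(t)\}.$$

**(c)** If $t'<t$ and $D(t)>\max\{1/2,D(t')\}$, then $L\cap(t',t)$ has positive Lebesgue measure.

Thus both spectra are Lebesgue null below $t$ if $D(t)<1/2$, and have positive measure below $t$ if $D(t)>1/2$.

**Corollary 2.** For every imaginary quadratic field, $D$ takes every value in $[0,2)$, and $t\mapsto\dim_H(L\cap(-\infty,t))$ is a continuous surjection onto $[0,1]$. For $\mathbb Q(i)$, both functions vanish exactly on $(-\infty,2]$.

We do not decide whether $L\cap(-\infty,t)$ has interior whenever $D(t)>1/2$. Nor do we determine the measure of the spectra on an interval where $D\equiv1/2$, should one exist.

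### Previous work

Moreira [Mo] proved (a) and the dimension formula for $\mathrm{PSL}_2(\mathbb Z)$. In that case $D$ first reaches $1/2$ at $3.334384\ldots$ [MMPV]. There are analogues for generic horseshoes of surface maps [CMM, LMV] and of geodesic flows on surfaces [CMR]. All of these concern one-dimensional unstable manifolds.

For $\mathbb Q(i)$, Schmidt [Sc] determined the spectra below $2$. Parkkonen and Paulin [PP] proved the existence of Hall rays in higher dimensions. Recently Cheng, Erazo, Moreira and Vasconcelos [CEMV] proved continuity of dimension for the part of the Gaussian spectrum that comes from the line $\operatorname{Re}z=1/2$. For the full Gaussian spectrum they deduced that $L\cap(-\infty,2+\varepsilon)$ has positive dimension. To my knowledge, Theorem 1 was not known for any lattice with $n\ge2$.

We also need a projection theorem, Theorem 5 below. Related dimension results are in [HS, Py]. Algom, Rodriguez Hertz and Wang [ARW] recently proved absolute continuity for convolutions of nonlinear self-conformal measures on the line and for projections of planar ones; see also [AC]. For the modular group, positive measure can also be approached by combining [ARW] with the Cantor sets of [Mo], and I claim no priority for that case. Here we need nonlinear functions of two Cantor sets in arbitrary dimension, and we give a self-contained proof.

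### Method

Like [CEMV], we restrict to a round subsphere of the boundary on which the spectrum is modelled by a horseshoe, with height a maximum of finitely many smooth functions. They use one arithmetically chosen line. We attach a subsphere and a horseshoe to every compactly supported ergodic measure of positive entropy, so that no dimension is lost.

The main difficulty is to keep the horseshoe *strictly* below the given height. Moreira does this using the order of the real line. We replace order by a convexity argument (Section 3).

### Conventions

By Selberg's lemma we may pass to a torsion-free subgroup of finite index without changing $H$. Let $X=T^1(\Gamma\backslash\mathbb H)$. We use these standard facts about cusps:

- $\log H$ is $1$-Lipschitz, and the sets $\{H\le t\}\subset X$ are compact.
- For some $t_0$, the horoballs $\{H_p>t_0\}$ are disjoint. In particular, only finitely many $H_p$ attain the maximum $H$ on a given compact set.

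Let $F_p(\xi,\eta)$ be the maximum of $H_p$ on the geodesic from $\eta$ to $\xi$. In coordinates with $p=\infty$, it is a constant multiple of $|\xi-\eta|$. So it is smooth where $\xi,\eta,p$ are distinct.

The letters $c,C$ denote positive constants that may change from line to line. The empty set has dimension and entropy $0$.

## 2. Upper bounds

Let $\Omega_t=\{v\in X:m(v)\le t\}$. This is a compact invariant set. Let $\tilde\Omega_t$ be its lift to $T^1\mathbb H$, and let $h(t)$ be its topological entropy.

**Lemma 3.** The function $h$ is right-continuous, $D(t)\le h(t)$, $L\subset M$, and
$$\overline{\dim}_B(M\cap(-\infty,t])\le2h(t).$$

*Proof.* The flow on $\Omega_{t+1}$ is expansive, so entropy is upper semicontinuous on its invariant measures [Bo]. Since $\Omega_t=\bigcap_{t'>t}\Omega_{t'}$, the variational principle gives right-continuity.

Let $Q\subset T^1\mathbb H$ be compact. Two vectors of $Q$ whose orbits stay close during $[0,T]$ have forward endpoints at spherical distance $O(e^{-T})$. Lifting spanning sets, and then reversing time, gives
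$$\overline{\dim}_B\{v^\pm:v\in Q\cap\tilde\Omega_t\}\le h(t).\tag{2.1}$$

Suppose $k(\xi)\le t$, and let $\varepsilon>0$. A ray towards $\xi$ has its $\omega$-limit set in $\Omega_t$. So there are arbitrarily close vectors $v$ and $w\in\tilde\Omega_t$ such that $v^+=\xi$ and $H\le t+\varepsilon$ on the forward ray of $v$. The geodesic from $w^-$ to $\xi$ is uniformly close to the union of this ray and the backward ray of $w$. It therefore lies in $\tilde\Omega_{t+2\varepsilon}$. By (2.1), $D(t)\le h(t+2\varepsilon)$. Letting $\varepsilon\to0$ gives $D(t)\le h(t)$.

Let $a\in L\cup M$ with $a\le t$. Take a limit in $X$ of vectors on the corresponding orbit whose heights tend to $a$, at times tending to $+\infty$ in the Lagrange case. This gives $v\in\Omega_a$ with $H(v)=a$, so $a\in M$. Lifting $v$ to a compact set $Q$ depending only on $t$, we have $a=F_p(v^+,v^-)$ for one of finitely many $p$.

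Bounded geodesics have no parabolic endpoints. Hence each $F_p$ is Lipschitz on the compact set $\{(v^+,v^-):v\in Q\cap\tilde\Omega_t\}$. Now apply (2.1). ∎

## 3. Typical geodesics approach the top height slowly

**Proposition 4.** Let $\mu$ be an ergodic invariant probability measure on $\Omega_t$ with entropy $h>0$. For $\mu$-almost every $v$ there is $c>0$ such that
$$H(\phi_sv)\le t-ce^{-|s|/2}\qquad\text{for all }s\in\mathbb R.$$

*Proof.* Each strong unstable leaf $W=W(v)$ in $T^1\mathbb H$ is a Euclidean space, and $\phi_s:W\to\phi_sW$ is a similarity of ratio $e^s$. We use the leafwise measures $\mu_W$ of $\mu$. These are Radon measures, defined up to scalars on almost every leaf, with the following properties ([EL, §§6–7], [LY]):

1. $\phi_1$ carries $\mu_W$ to a multiple of $\mu_{\phi_1W}$.
2. A Borel set is $\mu$-null if and only if its lift is $\mu_W$-null on almost every leaf.
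3. For almost every $v$, $\log\mu_W(B(v,\rho))/\log\rho\to h$ as $\rho\to0$.

Write $E_W=\operatorname{supp}\mu_W$. Almost surely, $v\in E_W\subset\tilde\Omega_t$ and $E_W\neq\{v\}$.

**Step 1: the closed convex hull $V$ of $E_W$ is an affine subspace.** Let $j=\dim V$ and
$$\theta(v,\rho)=\rho^{-j}\operatorname{vol}_j(V\cap B(v,\rho)).$$
This function is bounded, and by convexity it is nonincreasing in $\rho$. Thus
$$\theta(\phi_1v,\rho)=\theta(v,\rho/e)\ge\theta(v,\rho).$$
Invariance of $\mu$ forces equality almost everywhere, for all $\rho\in e^{\mathbb Z}$. The homothety of ratio $1/e$ about $v$ therefore maps $V\cap B(v,\rho)$ onto $V\cap B(v,\rho/e)$. So $V$ is a cone with apex $v$.

By property 2, $\mu_W$-almost every point is an apex of $V$. The apexes of a closed convex cone form an affine subspace contained in the cone. This subspace contains $E_W$, so it equals $V$.

It follows that almost every $v$ lies in the interior, relative to $V$, of the convex hull of finitely many points of $E_W$. For an integer $R\ge1$, let $Y_R$ be the set of $v$ with this property: for every vector $z$ parallel to $V$, there is $w\in E_W$ with
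$$|w-v|\le R,\qquad (w-v)\cdot z\ge|z|/R.$$
The union of the $Y_R$ has full measure. By Birkhoff's theorem, for almost every $v$ there is $R$ such that $\{i\in\mathbb N:\phi_iv\in Y_R\}$ has positive density. In particular, the ratios of consecutive elements of this set tend to $1$.

**Step 2: a Borel–Cantelli estimate.** Fix a typical leaf. Choose coordinates in which it consists of the downward vectors at height $1$, and identify it with $\mathbb R^n$. Then $\infty\notin\Pi$, and $\phi_sw$ is based at $(w,e^{-s})$.

Put $r_p=h_p/t$. Since $\max_yH_p(w,y)=h_p/|w-p|$, we have
$$|w-p|\ge r_p\qquad(w\in E_W,\ p\in\Pi).\tag{3.1}$$
Let $p'$ be the orthogonal projection of $p$ to $V$, and put $\varepsilon=1/10$. We claim that for $\mu_W$-almost every $v$,
$$|v-p'|\ge r_p^{1+\varepsilon}\quad\text{whenever }|v-p|\le2r_p\text{ and }r_p\text{ is small enough.}\tag{3.2}$$

Choose $\eta>0$ with $(1+\varepsilon)(h-\eta)>h+\eta$. By property 3, it suffices to consider $v$ in a bounded set $E$ on which
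$$\rho^{h+\eta}\le\mu_W(B(v,\rho))\le\rho^{h-\eta}\qquad(\rho\le\rho_0).$$
Such a set is covered by $O(e^{i(h+\eta)})$ balls of radius $e^{-i}$. By disjointness of the horoballs, the points $p$ with $e^{-i-1}<r_p\le e^{-i}$ are $ce^{-i}$-separated. So only $O(e^{i(h+\eta)})$ of them lie within $2r_p$ of $E$. For each of these,
$$\mu_W\big(E\cap B(p',r_p^{1+\varepsilon})\big)=O\big(e^{-i(1+\varepsilon)(h-\eta)}\big).$$
The resulting series in $i$ converges, which proves (3.2).

**Step 3: improving (3.1).** Let $v$ satisfy the conclusions of both steps. Suppose $|v-p|\le2r_p$ with $r_p$ small, and put $\Delta=|v-p'|\in[r_p^{1+\varepsilon},2r_p]$.

By Step 1 there is $i$ such that $\phi_iv\in Y_R$ and $\rho=e^{-i}$ lies in $[\Delta^{1+\varepsilon},\Delta/R^3]$. Hence some $w\in E_W$ satisfies $|w-v|\le R\rho$ and
$$(w-v)\cdot(p-v)=(w-v)\cdot(p'-v)\ge\rho\Delta/R.$$
By (3.1),
$$r_p^2\le|w-p|^2\le|v-p|^2-\frac{2\rho\Delta}R+R^2\rho^2\le|v-p|^2-\frac{\rho\Delta}R.$$
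Since $\rho\Delta\ge r_p^{(1+\varepsilon)(2+\varepsilon)}=r_p^{2.31}$, for small $r_p$ we obtain
$$|v-p|\ge r_p(1+r_p^{1/2}).$$

Now let $s$ be large, put $y=e^{-s}$, and suppose $H(\phi_sv)=H_p(v,y)\ge t/2$. Then $|v-p|^2+y^2\le4r_py$. Together with (3.1), this gives $|v-p|\le2r_p$ and $y/4\le r_p\le4y$. Therefore
$$H(\phi_sv)\le\frac{tr_p}{|v-p|}\le t-ce^{-s/2}.$$

This proves the required bound for large positive $s$, for almost every $v$. Applying it to the image of $\mu$ under $v\mapsto-v$ handles large negative $s$.

Finally, by Poincaré recurrence, almost every orbit that reaches height $t$ does so at arbitrarily large times. We have just excluded this. So $H<t$ along almost every orbit, and decreasing $c$ handles bounded $s$. ∎

## 4. Smooth images of Möbius Cantor sets

A *system* in $\hat{\mathbb R}^d=\mathbb R^d\cup\{\infty\}$, $d\ge1$, consists of:

- disjoint closed balls $B^+,B^-\subset\mathbb R^d$;
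- a finite set $A$ of Möbius maps, each sending the complement of $\operatorname{int}B^-$ into $\operatorname{int}B^+$;
- positive weights $\pi_g$, $g\in A$, with sum $1$.

The images $gB^+$ may overlap. Each $g$ uniformly contracts the hyperbolic metric of the ball $\hat{\mathbb R}^d\setminus B^-$. So there is an attractor $K^+\subset B^+$, carrying the probability measure $\sigma^+=\sum\pi_g\,g_*\sigma^+$. The inverse maps form a system with the balls exchanged, which defines $K^-$ and $\sigma^-$.

A *sphere* means a round sphere or an affine subspace together with $\infty$. A $0$-sphere is a pair of points.

**Theorem 5.** Suppose that neither $K^+$ nor $K^-$ lies in a $(d-1)$-sphere. Suppose also that $\sigma^\pm(E)\le C(\operatorname{diam}E)^\alpha$ for all Borel $E$, where $\alpha>0$. Let $f$ be a real $C^2$ function near $B^+\times B^-$ whose two partial gradients vanish nowhere. Then
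$$\dim_Hf(K^+\times K^-)\ge\min\{1,2\alpha\}.$$
If $\alpha>1/2$, then $f_*(\sigma^+\times\sigma^-)$ is absolutely continuous.

### Derivatives

For a word $u$ in $A$, let $g_u$ be the composite of its letters, $\pi_u$ the product of their weights, and $r_u=\max_{B^+}\|Dg_u\|$. A *random word* has independent letters with law $\pi$.

If $u$ is nonempty, the pole $q_u=g_u^{-1}\infty$ lies in $B^-$, and
$$Dg_u(x)=T_u\,|x-q_u|^{-2}R_{x-q_u}.$$
Here $T_u\in G:=\mathbb R_{>0}\times O(d)$, and $R_y$ is the reflection in $y^\perp$. Differentiating gives, uniformly in $u$ and in $x,x+h\in B^+$,
$$Dg_u(x)^{-1}Dg_u(x+h)=\exp\big(Z(\beta,h)+O(|h|^2)\big),\tag{4.1}$$
where
$$\beta=\frac{x-q_u}{|x-q_u|^2},\qquad Z(\beta,h)=-2\big((\beta\cdot h)I+h\beta^T-\beta h^T\big).$$
The map $Z$ is bilinear, and its values span the Lie algebra of $G$. We also have the usual distortion bounds on $B^+$:
$$|g_ux-g_ux'|\asymp r_u|x-x'|,\qquad r_{uw}\asymp r_ur_w,\qquad e^{-C|u|}\le r_u\le Ce^{-c|u|}.$$

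For $\tau\in\mathbb R$, let $\mathcal V_{\tau,l}$ be the space of functions $|w|^{i\tau}Y(w/|w|)$ on $\mathbb R^d\setminus0$, where $Y$ is a spherical harmonic of degree $l$. (If $d=1$, then $l\in\{0,1\}$.) Give it the norm of $L^2(S^{d-1})$. The formula $U(J)\varphi(w)=\varphi(J^Tw)$ defines a unitary representation of $G$ on this space.

Define $N\ge0$ by $N^2=\tau^2+l(l+d-2)$. Let $(Z_i)$ be the basis of the Lie algebra consisting of $I$ and the elementary skew-symmetric matrices. The eigenvalue formula for the spherical Laplacian gives
$$\sum_i\|dU(Z_i)\varphi\|^2=N^2\|\varphi\|^2.\tag{4.2}$$
In particular, $\|dU(Z)\|\le CN|Z|$.

The next lemma is an elementary form of Dolgopyat's non-integrability argument [Do]; compare [SW].

**Lemma 6.** There are $c,C>0$ with the following property. Let $N\ge1$, and let $y$ be a random word of fixed length at least $C\log(2N)$. Then for every word $z$ and every $x\in B^+$,
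$$\|\mathbb E\,U(Dg_{zy}(x))\|\le1-c.$$

*Proof.* As $q\to\infty$, the sets $\{g_bx':b\in A^q\}$ converge to $K^+$, uniformly in $x'\in B^+$. Likewise the sets $\{g_a^{-1}\zeta:a\in A^q\}$ converge to $K^-$, uniformly in $\zeta\in B^-\cup\{\infty\}$. Fix $q$ so large that none of these sets lies in a $(d-1)$-sphere.

Let $\varepsilon\in(0,1)$ be a small constant, chosen below. Implied constants in this proof do not depend on it. Write $y=awby'$, where $|a|=|b|=q$ and $w$ is the shortest word following $a$ with $r_w\le\varepsilon/N$. Then $r_w\asymp\varepsilon/N$. The decomposition exists if the constant in the length hypothesis is large enough in terms of $\varepsilon$.

Condition on $w$ and $y'$. The words $a,b$ remain independent random words, and it suffices to bound the conditional expectation. Fix $a_0,b_0\in A^q$, and put
$$x_b=g_{wby'}x,\qquad h_b=x_b-x_{b_0},\qquad J_a=Dg_{za},\qquad\beta_a=\frac{x_{b_0}-q_{za}}{|x_{b_0}-q_{za}|^2}.$$

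Up to similarities of ratio $\asymp1$, the sets $\{x_b/r_w\}$ and $\{\beta_a\}$ are images of the sets in the first paragraph under inversions centred in $B^-$ and $B^+$ respectively. So neither lies in a hyperplane. By compactness, each of the families $\{h_b/r_w\}$ and $\{\beta_a-\beta_{a_0}\}$ expresses every unit vector with bounded coefficients. By bilinearity,
$$\text{each }r_wZ_i\text{ is a combination of the }Z_{ab}:=Z(\beta_a-\beta_{a_0},h_b)\text{ with bounded coefficients.}\tag{4.3}$$

Write $X_{ab}=Dg_{zy}(x)=J_a(x_b)Dg_{wby'}(x)$, and let $\|\mathbb E\,U(X_{ab})\|=1-\eta$. There are unit vectors $\varphi,\varphi'$ with $\mathbb E\|U(X_{ab})\varphi-\varphi'\|^2=2\eta$. Each pair $(a,b)$ has probability bounded below, so
$$\|U(X_{ab})\varphi-\varphi'\|=O(\sqrt\eta)\qquad\text{for all }a,b.$$
Hence $X_{a_0b_0}X_{ab_0}^{-1}X_{ab}X_{a_0b}^{-1}$ moves $\varphi'$ by $O(\sqrt\eta)$. Conjugating and using (4.1), we see that the unit vector $\varphi''=U(J_{a_0}(x_{b_0}))^{-1}\varphi'$ is moved by $O(\sqrt\eta)$ under
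$$J_a(x_{b_0})^{-1}J_a(x_b)\,J_{a_0}(x_b)^{-1}J_{a_0}(x_{b_0})=\exp\big(Z_{ab}+O(r_w^2)\big).$$

Since $Nr_w\asymp\varepsilon$, Taylor's formula gives $\|dU(Z_{ab})\varphi''\|=O(\sqrt\eta+\varepsilon^2)$. By (4.2) and (4.3), $\varepsilon=O(\sqrt\eta+\varepsilon^2)$. For $\varepsilon$ small and fixed, this forces $\eta\ge c$. ∎

**Lemma 7.** Let $u$ be a random word of length $m$. For every word $z$, all $x\in B^+$, all $\zeta,w\in\mathbb R^d\setminus0$ and all $0<\delta<1/4$,
$$\mathbb P\big(|Dg_{zu}(x)^T\zeta-w|\le\delta|w|\big)\le C\delta^d+C\delta^{-C}e^{-c\sqrt m}.$$

*Proof.* We first show that for $N\ge1$,
$$\|\mathbb E\,U(Dg_{zu}(x))\|\le CNe^{-c\sqrt m}.\tag{4.4}$$
Let $\ell=\lfloor\sqrt m\rfloor$. We may assume that $\ell$ satisfies the length hypothesis of Lemma 6, since otherwise (4.4) is trivial for suitable constants.

Put $j=\lfloor m/(2\ell)\rfloor$ and write $zu=z_0y_1z_1\cdots y_jz_j$, with $|y_i|=|z_i|=\ell$ for $i\ge1$. Condition on all the $z_i$. The chain rule gives
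$$Dg_{zu}(x)=Dg_{z_0y_1}(x_1)\cdots Dg_{z_{j-1}y_j}(x_j)\,Dg_{z_j}(x),\qquad x_i\in g_{z_i}B^+.$$
By (4.1), replacing each $x_i$ by $g_{z_i}x$ changes the image of this product under $U$ by $O(jNe^{-c\ell})$. After the replacement the factors are independent. By Lemma 6, the expectation of the image of the new product has norm at most $(1-c)^j$. This proves (4.4).

Rescale $\zeta$ so that $|w|=1$. Let $\Phi\ge0$ be a standard bump function equal to $1$ on $B(w,\delta)$ and supported in $B(w,2\delta)$. Fourier expansion on $\mathbb R^d\setminus0\cong\mathbb R\times S^{d-1}$ gives
$$\Phi=\sum_l\int\Phi_{\tau,l}\,d\tau,\qquad\Phi_{\tau,l}\in\mathcal V_{\tau,l}.$$
The probability in question is at most
$$\sum_l\int\big|\big(\mathbb E\,U(Dg_{zu}(x))\Phi_{\tau,l}\big)(\zeta)\big|\,d\tau.$$

If $N<1$, then $|\tau|<1$, $l\le1$ and $\sup|\Phi_{\tau,l}|=O(\delta^d)$. These terms contribute $O(\delta^d)$.

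If $N\ge1$, then $\sup|\varphi|\le CN^d\|\varphi\|$ on $\mathcal V_{\tau,l}$. Integration by parts gives $\|\Phi_{\tau,l}\|\le C_b(\delta N)^{-2b}$ for every integer $b\ge1$. Taking $b=d+2$ and using (4.4), these terms contribute $O(\delta^{-C}e^{-c\sqrt m})$. ∎

### Proof of Theorem 5

If $\alpha>1/2$, let $\lambda$ be the point mass at $0$ and put $\alpha_0=0$. Otherwise let $\lambda$ be the natural measure on a central Cantor set $C_0\subset\mathbb R$ of any dimension $\alpha_0\in(1-2\alpha,1)$. We prove that
$$\nu=f_*(\sigma^+\times\sigma^-)*\lambda$$
is absolutely continuous. In the first case this is the theorem. In the second case it gives
$$1=\dim_H\big(f(K^+\times K^-)+C_0\big)\le\dim_Hf(K^+\times K^-)+\alpha_0,$$
because $C_0$ has box dimension $\alpha_0$. We then let $\alpha_0\downarrow1-2\alpha$.

Let $\psi_\rho(x)=\rho^{-1}\psi(x/\rho)$ be a smooth compactly supported approximate identity, and put $\chi_\rho=\psi_{\rho/e}-\psi_\rho$. It suffices to prove
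$$\sum_{j\ge1}\|\nu*\chi_{e^{-j}}\|_1<\infty,\tag{4.5}$$
since then $\nu*\psi_{e^{-j}}$ converges in $L^1$.

**An averaged estimate.** This step is Kaufman's Fourier proof of Marstrand's theorem. Fix $\gamma\in(0,1)$ with $1+2\gamma<2\alpha+\alpha_0$. Let $\sigma$ be a probability measure on a fixed ball in $\mathbb R^{2d}\times\mathbb R$ satisfying $\sigma(E)\le C(\operatorname{diam}E)^{2\alpha+\alpha_0}$. For $W\in\mathbb R^{2d}$, let $\sigma_W$ be its image under $(x,z)\mapsto W\cdot x+z$. For $0<\delta<1$ put
$$G_\sigma(W)=\|\sigma_W*\chi_\delta\|_1.$$
Let $\mathcal B\subset\mathbb R^{2d}$ be a fixed ball. We use Cauchy–Schwarz, Plancherel, the bound $|\hat\chi_\delta(\tau)|\le C|\delta\tau|^\gamma$, and the substitution $\zeta=(\tau W,\tau)$. They give
$$\int_{\mathcal B}G_\sigma^2\le C\int_{\mathcal B}\int_{\mathbb R}|\hat\sigma(\tau W,\tau)|^2|\delta\tau|^{2\gamma}\,d\tau\,dW\le C\delta^{2\gamma}\int|\hat\sigma(\zeta)|^2|\zeta|^{2\gamma-2d}\,d\zeta.$$
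The last integral is a constant times the $(1+2\gamma)$-energy of $\sigma$, which is bounded. Hence
$$\int_{\mathcal B}G_\sigma\le C\delta^\gamma.\tag{4.6}$$
Also, $\|\chi_\delta'\|_1=O(1/\delta)$. So moving every point of a probability measure by at most $\varepsilon$ changes its convolution with $\chi_\delta$ by $O(\varepsilon/\delta)$ in $L^1$. In particular, $G_\sigma$ is $O(1/\delta)$-Lipschitz.

**Linearization.** For large $j$ put
$$\ell=\lfloor\sqrt j\rfloor,\qquad\delta=e^{-\kappa\sqrt j},\qquad r=e^{-j}/\delta,$$
where $\kappa>0$ is a small constant. The index $i\in\{+,-\}$ will refer to the given system or its inverse.

Let $\mathcal W_i$ be the set of words $u$ of system $i$ such that $r_u\le r$ and no proper prefix has this property. Such words satisfy $r_u\asymp r$ and $|u|\asymp j$. Moreover $\sigma^i=\sum_{u\in\mathcal W_i}\pi_u(g_u)_*\sigma^i$.

Write $u_i\in\mathcal W_i$ as $z_iy_iw_i$, with $|z_i|=|w_i|=\ell$. Fix points $o_i\in B^i$ and define
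$$(\zeta_+,\zeta_-)=\nabla f(g_{z_+}o_+,g_{z_-}o_-),$$
$$\tilde x_i=\frac{g_{w_i}x_i-g_{w_i}o_i}{r_{w_i}},\qquad W_i=\frac{r_{w_i}}r\,Dg_{z_iy_i}(g_{w_i}o_i)^T\zeta_i.$$
Then $C_1^{-1}\le|W_i|\le C_1$ for a constant $C_1$.

The gradient of $f$ varies by $O(e^{-c\ell})$ on $g_{z_+}B^+\times g_{z_-}B^-$. By (4.1), $Dg_{z_iy_i}$ varies by a relative error $O(e^{-c\ell})$ on $g_{w_i}B^i$. Consequently,
$$f(g_{u_+}x_+,g_{u_-}x_-)=\text{const}+r\big(W_+\cdot\tilde x_++W_-\cdot\tilde x_-+O(e^{-c\ell})\big).$$

The measure $\lambda$ is an average of translates of one copy of itself scaled by a factor $\asymp r$. Let $\tilde\lambda$ be this copy dilated by $1/r$. Let $\sigma$ be the product of the laws of $\tilde x_+$ and $\tilde x_-$, where $x_i$ has law $\sigma^i$, with $\tilde\lambda$. For fixed $j$, this measure depends only on $w_+,w_-$, and it satisfies the hypotheses of (4.6) uniformly. The triangle inequality and rescaling give
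$$\|\nu*\chi_{e^{-j}}\|_1\le\sum_{u_+\in\mathcal W_+,\ u_-\in\mathcal W_-}\pi_{u_+}\pi_{u_-}G_\sigma(W_+,W_-)+O(e^{-c\ell}/\delta).\tag{4.7}$$

**Averaging.** Fix $z_\pm$, $w_\pm$ and the two lengths $|y_\pm|\asymp j$. Enlarge the sum to all words $y_\pm$ of these lengths for which $C_1^{-1}\le|W_\pm|\le C_1$. We may now treat $y_+,y_-$ as independent random words, restricted to this event.

If $\kappa$ is small, Lemma 7 shows that each cube of side $\delta^2$ in $\mathbb R^{2d}$ receives probability $O(\delta^{4d})$. This is a bounded multiple of its volume. On such a cube, $G_\sigma$ varies by $O(\delta)$. By (4.6), the sum over $y_\pm$ with weights $\pi_{y_+}\pi_{y_-}$ is therefore $O(\delta^\gamma)$.

Now average over $z_\pm,w_\pm$ and sum over the $O(j^2)$ pairs of lengths. For small $\kappa$, (4.7) becomes
$$\|\nu*\chi_{e^{-j}}\|_1=O\big(j^2\delta^\gamma+e^{-c\ell}/\delta\big)=O\big(e^{-c'\sqrt j}\big)$$
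with $c'>0$. This proves (4.5). ∎

## 5. Horseshoes strictly below the top height

**Proposition 8.** Let $\mu$ be a compactly supported ergodic invariant probability measure on $X$, with entropy greater than $\alpha>0$. Put $t=\max_{\operatorname{supp}\mu}H$, and let $t'<t$. Then:

1. $D(t'')\ge\alpha$ for some $t''<t$.
2. $\dim_H(L\cap(t',t))\ge\min\{1,2\alpha\}$.
3. If $\alpha>1/2$, then $L\cap(t',t)$ has positive Lebesgue measure.

*Proof.* Steps 1–3 follow Katok's horseshoe construction [Ka], with Proposition 4 controlling the height. The concatenation in Step 5 is the device used in [Mo, CEMV].

**Step 1: returns.** Choose $\alpha'$ strictly between $\alpha$ and the entropy. By Proposition 4 and the Brin–Katok local entropy theorem [BK], there are a compact set $P$ of positive measure and constants $c_0,\varepsilon_0,T_0>0$ such that every $v\in P$ satisfies
$$\log H(\phi_sv)\le\log t-c_0e^{-|s|/2}\qquad(s\in\mathbb R),\tag{5.1}$$
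$$\mu\{w:\operatorname{dist}(\phi_sw,\phi_sv)\le\varepsilon_0\text{ for }0\le s\le T\}\le e^{-\alpha'T}\qquad(T\ge T_0).\tag{5.2}$$

Lift a vector in the support of $\mu|_P$. Choose coordinates in which it is based at $o=(0,1)$ and has endpoints $\pm e_1$. Let $B^\pm\subset\mathbb R^n$ be the closed balls of small radius $\varepsilon$ about $\pm e_1$.

Let $Q$ be the set of lifts $v$ of vectors of $P$ that are based within $\varepsilon$ of $o$ and have $v^\pm$ within $\varepsilon/2$ of $\pm e_1$. For small $\varepsilon$, the set $Q$ projects injectively onto a set $\bar Q\subset X$ of positive measure. In the estimates below that display $\varepsilon$, the constants are independent of $\varepsilon$.

Call $g\in\Gamma$ a *return with data $(v,T)$* if $v\in Q$, $T\ge T_0$ and $\phi_Tv\in gQ$. In that case
$$g=\kappa\,a_T\,\kappa'^{-1}.$$
Here $a_T$ is dilation by $e^{-T}$, and $\kappa,\kappa'$ are isometries taking the downward vector at $o$ to $v$ and to $g^{-1}\phi_Tv\in Q$. These isometries lie in a fixed compact set. The points $\kappa(0)$ and $\kappa'(\infty)$ lie within $\varepsilon/2$ of $e_1$ and $-e_1$ respectively.

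After increasing $T_0$, every return therefore maps the complement of $\operatorname{int}B^-$ into $\operatorname{int}B^+$. Moreover, $\|Dg\|$ on $B^+$ and $\|Dg^{-1}\|$ on $B^-$ are $\asymp e^{-T}$ and at most $1/2$.

**Step 2: the height of a concatenation.** For a sequence of returns $\omega=(g_i)_{i\in\mathbb Z}$, let $\gamma_\omega$ be the geodesic from
$$\lim_{j\to\infty}g_{-1}^{-1}\cdots g_{-j}^{-1}B^-\qquad\text{to}\qquad\lim_{j\to\infty}g_0\cdots g_jB^+.$$
Shifting $\omega$ replaces $\gamma_\omega$ by $g_0^{-1}\gamma_\omega$. So $\gamma_\omega$ crosses the hyperplane $\Sigma=\{x_1=0\}$ within $O(\varepsilon)$ of $o$, and crosses $g_0\Sigma$ within $O(\varepsilon)$ of $g_0o$.

Let $I(\omega)$ be the segment between these crossings, and put $\mathcal H(\omega)=\max_{I(\omega)}H$. Modulo $\Gamma$, the segments of the successive shifts of $\omega$ are consecutive pieces of the whole geodesic. On sequences from any finite set of returns, $\mathcal H$ is continuous.

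Let $g_0$ have data $(v,T)$. The backward endpoint of $\kappa^{-1}\gamma_\omega$ has norm at least $c/\varepsilon$, and its forward endpoint has norm $O(\varepsilon e^{-T})$. So for $-1\le s\le T+1$, its descending part meets Euclidean height $e^{-s}$ at horizontal distance $O(\varepsilon(e^{-T}+e^{-2s}))$ from the vertical axis. The corresponding point $\gamma_\omega(s)$ satisfies
$$\operatorname{dist}\big(\gamma_\omega(s),\text{base point of }\phi_sv\big)=O(\varepsilon e^{-\tau}),\qquad\tau=\min\{|s|,|T-s|\}.\tag{5.3}$$
The segment $I(\omega)$ lies in $\gamma_\omega([-1,T+1])$ and contains $\gamma_\omega([1,T-1])$.

Applying (5.1) at both $v$ and $\phi_Tv$ gives $\log H(\phi_sv)\le\log t-c_0e^{-\tau/2}$. Recall that $\log H$ is $1$-Lipschitz. If $\varepsilon$ was chosen small compared with $c_0$, then (5.3) yields
$$\mathcal H(\omega)\le t\exp\big(-\tfrac12c_0e^{-T}\big)<t.\tag{5.4}$$
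This bound depends only on $g_0$.

**Step 3: many separated returns.** By the ergodic theorem, $\mu(\bar Q\cap\phi_{-T}\bar Q)\ge\mu(\bar Q)^2/2$ for arbitrarily large $T$. For a given $g$, the vectors $v\in Q$ with $\phi_Tv\in gQ$ stay $O(\varepsilon)$-close to one another during $[0,T]$, by convexity of distance. If $\varepsilon$ is small compared with $\varepsilon_0$, then (5.2) gives at least $ce^{\alpha'T}$ returns with time $T$.

If $g$ is such a return and $\xi\in gB^+$, then the point at distance $T$ along the ray from $o$ to $\xi$ is within $O(1)$ of $go$. Thus $gB^+\cap g'B^+\ne\emptyset$ implies $\operatorname{dist}(go,g'o)=O(1)$. By discreteness, each $gB^+$ meets only $O(1)$ others. The same holds for the balls $g^{-1}B^-$.

We can therefore select a set $A_0$ of at least $ce^{\alpha'T}$ returns with time $T$ for which both families of balls are pairwise disjoint. For any return $g$, put
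$$\lambda_g=\min\Big\{\min_{B^+}\|Dg\|,\ \min_{B^-}\|Dg^{-1}\|\Big\}\le\tfrac12.$$
Fix $T$ so large that
$$|A_0|\min_{g\in A_0}\lambda_g^\alpha>1.\tag{5.5}$$

**Step 4: the subsphere and the measures.** For a finite set of returns $A\supset A_0$, the attractors $K_A^\pm$ are infinite and have no isolated points. Let $S_A$ be the smallest sphere containing $K_A^+$, possibly the whole boundary.

For $g\in A$, the sphere $gS_A$ is the smallest one containing $gK_A^+$. So it lies in $S_A$, and by dimension it equals $S_A$. Being closed, infinite and invariant, $S_A$ contains the repelling fixed point of $g$, and hence contains $K_A^-$. By symmetry, it is also the smallest sphere containing $K_A^-$.

Choose $A$ so that $\dim S_A$ is maximal, and write $S=S_A$ and $K^\pm=K_A^\pm$. For any return $g$ we then have $S_{A\cup\{g\}}=S$. Thus **every return preserves $S$**.

Give the elements of $A_0$ equal weights, and give the other elements of $A$ very small positive weights. By (5.5), we can arrange that
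$$\max_{g\in A_0}\pi_g\lambda_g^{-\alpha}+\sum_{g\in A\setminus A_0}\pi_g\lambda_g^{-\alpha}\le1.$$
Let $\Phi(r)$ be the supremum of $\sigma^+(E)$ over Borel sets of diameter at most $r$. Let $r_0$ be the least distance between the balls $gB^+$, $g\in A_0$. For $r<r_0$,
$$\Phi(r)\le\max_{g\in A_0}\pi_g\Phi(r/\lambda_g)+\sum_{g\in A\setminus A_0}\pi_g\Phi(r/\lambda_g).$$
The bound $\Phi(r)\le(r/r_0)^\alpha$ is trivial for $r\ge r_0$. It follows for all $r$ by induction on dyadic scales. The same argument applies to $\sigma^-$, so
$$\sigma^\pm(E)\le C(\operatorname{diam}E)^\alpha.\tag{5.6}$$

By (5.4), there is $t''\in(t',t)$ such that $\mathcal H(\omega)\le t''$ whenever $g_0\in A$, whatever the other returns in $\omega$ may be. Hence $k\le t''$ on $K^+$. By (5.6), $D(t'')\ge\alpha$. This proves assertion 1.

**Step 5: a marked peak.** The open set $\{H>(t+t'')/2\}$ has positive measure. By ergodicity, a typical orbit starting in $\bar Q$ visits both this set and $\bar Q$ at arbitrarily large times. So there is a return $g_*$ with data $(v,T)$ such that $H(\phi_sv)>(t+t'')/2$ at a time $s$ with $\min\{s,T-s\}$ as large as we wish. By (5.3) and (5.4), we may choose it so that
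$$t''<\mathcal H(\omega)<t\qquad\text{whenever }g_0=g_*.$$

Given $(\xi,\eta)\in K^+\times K^-$, choose $\omega$ with $g_0=g_*$ and all other $g_i\in A$, such that $\gamma_\omega$ runs from $\eta$ to $g_*\xi$. All other segments have height at most $t''$. So the maximum of $H$ on this geodesic is $\Psi(\xi,\eta):=\mathcal H(\omega)$. It is attained on $I(\omega)$, which lies in a fixed compact set. Consequently, for a finite set $\Pi_0\subset\Pi$,
$$\Psi(\xi,\eta)=\max_{p\in\Pi_0}F_p(g_*\xi,\eta).\tag{5.7}$$

Form a new sequence by concatenating the blocks $g_{-j}\cdots g_{-1}g_*g_1\cdots g_j$ for $j=1,2,\dots$, preceded by any past in $A$. At the occurrences of $g_*$, the values of $\mathcal H$ tend to $\Psi(\xi,\eta)$. At all other positions they are at most $t''$. The resulting geodesic therefore has Lagrange value $\Psi(\xi,\eta)$, and
$$\Psi(K^+\times K^-)\subset L\cap(t',t).\tag{5.8}$$

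**Step 6: applying Theorem 5.** By (5.7), finitely many closed sets $\{\Psi=F_p(g_*\cdot,\cdot)\}$ cover $K^+\times K^-$. One of them has nonempty relative interior $O$. Fix the corresponding $p$. It is not an endpoint of any of our geodesics, since they have bounded height.

In coordinates with $p=\infty$, the function $F_p$ is a multiple of Euclidean distance, and $S$ is an affine subspace or a round sphere. At a pair of distinct points of $S$, both partial gradients of $F_p|_{S\times S}$ are nonzero unless $S$ is round and the points are antipodal. Since $g_*S=S$ and $K^+$ has no isolated points, we can choose $(\xi_0,\eta_0)\in O$ such that both gradients are nonzero at $(g_*\xi_0,\eta_0)$.

Choose long words $u,w$ in $A$ with $\xi_0\in g_uK^+$ and $\eta_0\in g_w^{-1}K^-$. The function
$$f(x,y)=F_p(g_*g_ux,\ g_w^{-1}y)$$
is then smooth near $(B^+\cap S)\times(B^-\cap S)$, with nonvanishing partial gradients along $S$. Also $f(K^+\times K^-)\subset\Psi(O)$.

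The sphere $S$ has dimension $d\ge1$, so it is connected and contains a point outside $B^+\cup B^-$. Identify $S$ with $\hat{\mathbb R}^d$ by a Möbius map sending this point to $\infty$. The restriction of $A$ to $S$ is a system. By Step 4, it satisfies the hypotheses of Theorem 5. That theorem and (5.8) give assertions 2 and 3. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Suppose $0<\alpha<h(t)$. By the variational principle, $\Omega_t$ carries an ergodic measure $\mu$ of entropy greater than $\alpha$. Its top height $t_\mu=\max_{\operatorname{supp}\mu}H$ is at most $t$. By Proposition 8, $D(t'')\ge\alpha$ for some $t''<t$. With Lemma 3 this gives
$$h(t)\le\sup_{t''<t}D(t'')\le D(t)\le h(t).$$
These inequalities also hold when $h(t)=0$. Hence $D=h$, and this function is left-continuous. It is right-continuous by Lemma 3. This proves (a).

Proposition 8 also gives $\dim_H(L\cap(-\infty,t))\ge\min\{1,2\alpha\}$. Let $\alpha\uparrow D(t)$ and use the upper bound in Lemma 3. This proves (b).

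For (c), choose $\alpha$ with $\max\{1/2,D(t')\}<\alpha<D(t)$, and take $\mu$ as above. Its entropy exceeds $h(t')$, so $t'<t_\mu\le t$. Assertion 3 of Proposition 8 applies. ∎

*Proof of Corollary 2.* The endpoints of bounded geodesic rays form a set of full Hausdorff dimension [Da], so $D(t)\to2$ as $t\to\infty$. Also $D(0)=0$. The first assertions now follow from Theorem 1.

For $\mathbb Q(i)$, the set $L\cap(-\infty,2)$ is countable [Sc], while $L\cap(-\infty,t)$ has positive dimension for $t>2$ [CEMV]. The last assertion follows from Theorem 1(b). ∎
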